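\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newtheorem{thr}{Theorem}[section]
\newtheorem{co}[thr]{Corollary}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}

\begin{document}

\title[Recognition of symplectic $4$-manifolds]
{On the recognition problem for simply connected symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed, simply connected, minimal symplectic $4$-manifold that
no algorithm can recognize, up to symplectomorphism or up to deformation, among
the symplectic manifolds homeomorphic to it. The obstruction is the fundamental
group of the complement of a collection of pseudoholomorphic tori that split off
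the canonical class.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

By a theorem of Taubes \cite{T}, the canonical class of a symplectic
$4$-manifold with $b_+>1$ is carried by a pseudoholomorphic curve. It is natural
to search the components of this curve for new invariants. Fintushel and Stern
\cite{FS3} constructed simply connected manifolds whose canonical class has a
symplectic representative with a prescribed number of components of each genus,
and asked whether these numbers are invariants. Vidussi \cite{V1} showed that
they are not, and left open the possibility that suitably chosen representatives
carry invariant information.

Behind these questions lies the problem of classifying simply connected
symplectic $4$-manifolds. The hypothesis on $\pi_1$ is what gives that problem a
chance. Every finitely presented group is the fundamental group of a closed
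symplectic $4$-manifold \cite{G1}, and Markov's proof that $4$-manifolds cannot
be classified by an algorithm \cite{Ma} rests on the fundamental group. For closed
simply connected manifolds, homeomorphism can be decided in dimension $4$
\cite{Fr}, and diffeomorphism in dimension at least $5$ \cite{NW}. Seidel
\cite{Se1} and McLean \cite{ML} found undecidable problems of a purely symplectic
nature, but these concern open manifolds of high dimension. As far as we know,
the closed, simply connected, $4$-dimensional case has remained open.

We will show that certain genus one components of pseudoholomorphic
representatives of the canonical class remember a group, and that this is enough
to make the classification impossible. Two symplectic manifolds are called
\emph{deformation equivalent} if, after a diffeomorphism, their forms are joined
by a path of symplectic forms. If $A$ and $B$ contain symplectic copies of a
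surface $\Sigma$ with product neighborhoods, we write $A\#_\psi B$ for their
symplectic sum \cite{G1}, glued by an area preserving diffeomorphism $\psi$ of
$\Sigma$.

\begin{thr}\label{main}
There exist closed symplectic $4$-manifolds $A,B\supset\Sigma$, a computable
sequence $\psi_n$ of words in finitely many area preserving diffeomorphisms of
$\Sigma$, and a nonrecursive set of integers $\mathcal S$, such that the manifolds
\[ X=A\#_{\id}B,\qquad X_n=A\#_{\psi_n}B \]
have the following properties.
\begin{enumerate}
\item They are simply connected, minimal, and all homeomorphic.
\item If $n\in\mathcal S$, then $X_n$ is symplectomorphic to $X$.
\item Each deformation equivalence class contains $X_n$ for at most finitely many
$n\notin\mathcal S$.
\end{enumerate}
In particular, no algorithm decides whether $X_n$ is symplectomorphic to $X$, and
none decides whether $X_n$ is deformation equivalent to $X$.
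\end{thr}

Thus no list of computable invariants, numerical or otherwise, can be complete.
We do not determine the diffeomorphism type of $X_n$ for $n\notin\mathcal S$, so
we do not settle the smooth version of the problem. We do obtain an alternative
between two questions that, to our knowledge, are both open.

\begin{co}\label{cor}
Let $X$ be the manifold of Theorem \ref{main}.
\begin{enumerate}
\item If $I$ is a symplectic invariant for which the equality $I(X_n)=I(X)$ can be
tested by an algorithm, then $I$ takes the value $I(X)$ on infinitely many
pairwise deformation inequivalent manifolds homeomorphic to $X$.
\item Either the diffeomorphism problem for closed, simply connected $4$-manifolds
is undecidable, or the smooth manifold $X$ carries infinitely many pairwise
deformation inequivalent symplectic forms.
\end{enumerate}
\end{co}

For comparison, the inequivalent forms of \cite{MT}, \cite{Sm} and \cite{V2} are
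told apart by their canonical classes, a method that can detect only finitely many
forms on a given manifold with $b_+>1$.

The idea of the proof is the following. We start from a manifold with a
complicated fundamental group, and kill the group by logarithmic transforms of
multiplicity two. The group survives in the complement of the multiple fibers.
These fibers are pseudoholomorphic, and they persist, together with their isotopy
class, under any deformation of the symplectic form. Hence the symplectic
structure determines the group up to finitely many possibilities. This gives (3).
For (2), we choose $A$ to be a Lefschetz fibration whose monodromy absorbs
$\psi_n$ whenever a certain word is trivial in the group.

Several ingredients have antecedents. The persistence argument is analogous to the
one for the unremovable periodic orbits of Asimov and Franks \cite{AF}; a
different refinement of the Gromov invariant beyond homology classes is due to
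Spano \cite{Sp}. The passage from a word problem to a membership problem is
Mihailova's \cite{Mi}, and Liberman and Teicher applied it to Hurwitz equivalence
in \cite{LT}. Lefschetz fibrations with prescribed fundamental group go back to
\cite{ABKP}, from which we borrow the device of making relators simple by adding
handles.

\medskip
{\bf Organization of the paper:} Section \ref{links} contains the persistence
result for links of tori. In Section \ref{log} we produce such links by
logarithmic transforms, and in Section \ref{lef} we construct the Lefschetz
fibration $A$. Section \ref{sums} assembles these pieces and proves Theorem
\ref{main} and Corollary \ref{cor}.

\section{Links of pseudoholomorphic tori}\label{links}

All almost complex structures will be tamed by the symplectic form under
consideration. A \emph{$J$-holomorphic cycle} is a finite sum of closed
irreducible $J$-holomorphic curves with positive multiplicities. We use the
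standard results on transversality, compactness, positivity of intersections and
adjunction; see \cite{MS} and \cite{Mc}. We also use Taubes' Gromov invariant
$\Gr(C)$, which counts embedded, possibly disconnected, curves in the class $C$
and is unchanged by deformations. When $b_+>1$, it agrees up to sign with the
Seiberg--Witten invariant of the spin$^c$ structure obtained by twisting the
canonical one by $C$, whose Chern class is $2C-K$ \cite{T}. In particular, it
vanishes for all but finitely many $C$.

Let $T=T_1\sqcup\dots\sqcup T_k$ be a union of disjoint embedded tori in a closed
symplectic $4$-manifold, whose classes are distinct, primitive and of square zero.
We call $T$ a \emph{rigid link} if there is a $J$ for which each $T_i$ is
$J$-holomorphic, is regular, and is the only $J$-holomorphic cycle in the class
$[T_i]$.

\begin{pr}\label{persist}
Let $T$ be a rigid link in $(X,\omega)$. Then $\Gr([T_i])=\pm1$ for every $i$.
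Moreover, let $\omega'$ be joined to $\omega$ by a path of symplectic forms, and
let $J'$ be a generic almost complex structure tamed by $\omega'$. Then $T$ is
smoothly isotopic to a union of disjoint $J'$-holomorphic tori.
\end{pr}

Here generic means that all simple $J'$-holomorphic curves are regular, a
condition that does not depend on $T$.

\begin{proof}
Let $C$ be a primitive class with $C^2=K\cdot C=0$; by adjunction, $[T_i]$ is such
a class. A simple sphere has index $2c_1-2$, and a simple torus has index $2c_1$.
Along a generic path of almost complex structures, therefore, simple spheres have
$c_1>0$ and simple tori have $c_1\geq0$. Each nonconstant component of a genus one
stable map covers one of these curves. If the map represents $C$, then no sphere
is covered, since $c_1(C)=0$. So its domain is a smooth torus. The map is simple
because $C$ is primitive, and it is an embedding by adjunction. By Gromov
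compactness, the tori in the class $C$ form a finite set for a generic almost
complex structure, and a compact $1$-manifold over a generic path.

Now replace the structure $J$ in the definition of a rigid link by a nearby generic
$J_0$. By compactness and the regularity of $T_i$, there is exactly one
$J_0$-holomorphic torus in the class $[T_i]$, it is close to $T_i$, and no other
curve contributes to $\Gr([T_i])$. This proves the first claim.

Join $J_0$ to $J_1=J'$ by a generic path $J_s$, tamed by the given path of forms.
The $1$-manifold of tori in the class $[T_i]$ has a single boundary point over
$s=0$, so the arc that starts there ends over $s=1$. Parametrize this arc by
$\tau\in[0,1]$. We obtain a path of embedded tori $T_i(\tau)$, holomorphic for
$J_{s_i(\tau)}$, with $s_i(0)=0$ and $s_i(1)=1$.

It remains to run these isotopies simultaneously. For $i\neq j$, positivity of
intersections shows that $T_i(\tau)$ and $T_j(\tau')$ are disjoint if
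$s_i(\tau)=s_j(\tau')$. By compactness, there is an $\epsilon>0$ such that they
are disjoint whenever $|s_i(\tau)-s_j(\tau')|<\epsilon$. Approximate each $s_i$ to
within $\epsilon/3$ by a piecewise linear map $\tilde s_i\colon[0,1]\to[0,1]$
fixing $0$ and $1$. The mountain climbing lemma \cite{W} provides continuous maps
$u_i\colon[0,1]\to[0,1]$, fixing $0$ and $1$, for which the functions
$\tilde s_i\circ u_i$ all coincide. Then
$\tau\mapsto\bigsqcup_iT_i(u_i(\tau))$ is a path of embedded links, as required.
\end{proof}

When $b_+>1$, the symmetry of the Seiberg--Witten invariants also gives
$\Gr(K-[T_i])\neq0$. So $T_i$ is a component of a pseudoholomorphic cycle that
represents the canonical class.

\begin{co}\label{finite}
Fix a deformation equivalence class of closed symplectic $4$-manifolds with
$b_+>1$. As $X$ ranges over this class and $T$ over the rigid links in $X$, the
group $\pi_1(X\setminus T)$ takes only finitely many isomorphism types.
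\end{co}

\begin{proof}
Fix one member $X'$ of the class and a generic $J'$ on it. There are finitely many
primitive classes $C$ with $C^2=K\cdot C=0$ and $\Gr(C)\neq0$, and each contains
finitely many $J'$-holomorphic tori. By Proposition \ref{persist}, each pair
$(X,T)$ is diffeomorphic to $X'$ together with a union of some of these tori.
\end{proof}

\section{Some rigid tori in logarithmic transforms}\label{log}

In a cusp neighborhood, a logarithmic transform can be performed symplectically by
means of a rational blowdown \cite{FS1}, \cite{Sy}. Our tori will carry
homotopically essential loops, so we give a direct construction, which also
exhibits the relevant pseudoholomorphic curves.

Let $(B_0,\omega)$ be a closed symplectic $4$-manifold. Suppose that it contains a
union $L=L_1\sqcup\dots\sqcup L_k$ of disjoint Lagrangian tori and, away from $L$,
a connected symplectic surface $\Sigma$ with a fixed closed product neighborhood.
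Let $m_i$ be the meridian of $L_i$, and let $\gamma_i$ be an essential simple
closed curve on $L_i$, pushed off by the Lagrangian framing. Form $B$ by replacing
a neighborhood of each $L_i$ with a copy of $T^2\times D^2$ whose meridian is
$2m_i+\gamma_i$. Denote by $T=\bigsqcup T_i$ the union of the new cores, so that
$B\setminus T=B_0\setminus L$.

\begin{pr}\label{rigid}
Assume that $H_1(B_0\setminus(L\cup\Sigma),\Z)=0$. Then $B$ has a symplectic form,
equal to $\omega$ on the neighborhood of $\Sigma$, with the following property:
$T$ is a rigid link in every symplectic sum $X=A\#_\psi B$ along $\Sigma$ for which
$H_1(X\setminus T,\Z)=0$.
\end{pr}

\begin{proof}
Choose a Weinstein neighborhood of $L_i$ with coordinates $q_1,q_2\in\R/2\pi\Z$ on
$L_i$, where $\gamma_i$ is the $q_1$-circle, and polar coordinates $(r,\phi)$,
$r<3r_0$, on the cotangent fiber. Put
\[ \alpha=\cos\phi\,dq_1+\sin\phi\,dq_2,\qquad
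\beta=-\sin\phi\,dq_1+\cos\phi\,dq_2. \]
Then $\omega=d(r\alpha)$ and $d\alpha=d\phi\wedge\beta$. The functions
$x=q_1-\phi/2$ and $z=re^{i\phi/2}$ identify $\{r>0\}$ with the complement of
$\{z=0\}$ in
\begin{equation}\label{model}
(T^2\times D^2)\big/\,(x,q_2,z)\sim(x+\pi,q_2,-z).
\end{equation}
A circle around $z=0$ represents $2m_i+\gamma_i$. So (\ref{model}) is a
neighborhood of $T_i=\{z=0\}$ in $B$.

We first define a closed, degenerate $2$-form $\lambda$ on $B$. Choose a smooth
function $g(r)$ with $g=0$ for $r\leq r_0$, with $g'>0$ for $r>r_0$, and with $g=r$
for $r\geq2r_0$. Choose $h(r)$ equal to $r$ for $r\leq2r_0$ and to zero near
$3r_0$. Set
\[ \lambda=d(g\alpha)+h\,dr\wedge d\phi \]
on each neighborhood, and $\lambda=\omega$ elsewhere. For $r\leq r_0$ this is twice
the area form of the $z$-disk, so it is smooth along $T_i$. Since
$\lambda^2=2gg'\,dr\wedge d\phi\wedge dq_2\wedge dq_1$, the form $\lambda$ is
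symplectic outside the sets $N_i=\{r\leq r_0\}$. For $0<r\leq2r_0$ we have
\begin{equation}\label{split}
\lambda=e^1\wedge e^2+\frac{gg'}{r}\,dq_2\wedge dq_1,\qquad
e^1=dr-\frac gr\,\beta,\quad e^2=r\,d\phi+g'\alpha.
\end{equation}

Let $\chi(r)$ be equal to $1$ near $0$ and to $0$ for $r\geq r_0$. On
$\{r\leq2r_0\}$, define $J$ by declaring that the forms
\[ e^1+\tfrac{\sqrt{-1}}2\,e^2,\qquad
dq_2+\sqrt{-1}\,\bigl(dq_1-\tfrac12\chi\,d\phi\bigr) \]
have type $(1,0)$. Near $T_i$ this is the complex structure with holomorphic
coordinates $z$ and $q_2+\sqrt{-1}\,x$. By (\ref{split}), $J$ is compatible with
$\lambda$ for $r>r_0$, and we extend it compatibly to the rest of $B$. Then
$\lambda(v,Jv)\geq0$ for every tangent vector $v$. For $v\neq0$, equality holds
exactly when $v$ is tangent to one of the tori $\{z=\mathrm{const}\}$ in some
$N_i$.

Next we perturb $\lambda$. The exact sequence
\begin{equation}\label{duals}
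H_2(B)\longrightarrow H_2(B,B\setminus(T\cup\Sigma))=\Z^{k+1}\longrightarrow
H_1(B\setminus(T\cup\Sigma))=0
\end{equation}
shows that $T_1,\dots,T_k,\Sigma$ have integral dual classes. Hence their classes
are primitive and linearly independent. So there is a closed $2$-form $\eta$ on
$B$ that equals $dq_2\wedge dx$ on each $N_i$ and vanishes near the neighborhood
of $\Sigma$. On the unit tangent bundle, $\eta(v,Jv)>0$ wherever
$\lambda(v,Jv)=0$. By compactness, $\lambda+\epsilon\eta$ tames $J$ for some
$\epsilon>0$. This is our symplectic form on $B$.

Finally, let $X=A\#_\psi B$. Extend $\lambda$ by the symplectic form of $A$ and
$\eta$ by zero, and take $J$ compatible with $\lambda$ on the side of $A$ and on
the gluing region. The sequence (\ref{duals}) for the pair $(X,X\setminus T)$
shows that the classes $[T_i]$ are primitive and independent in $H_2(X,\Z)$. A
$J$-holomorphic cycle in the class $[T_i]$ has $\lambda$-area zero. Each of its
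components is therefore a torus $\{z=\mathrm{const}\}$ in some $N_j$, and so it
either is $T_j$ or has class $2[T_j]$. By independence, the cycle is $T_i$. By
(\ref{model}), the normal bundle of $T_i$ is a nontrivial holomorphic line bundle
of order two. Its cohomology vanishes, so $T_i$ is regular.
\end{proof}

\section{A Lefschetz fibration with large monodromy}\label{lef}

In this section $G=\langle g_1,\dots,g_k\mid R_1,\dots,R_l\rangle$ is a finitely
presented perfect group, and $F$ is the free group on the $g_i$. We write
$\ncl{\,\cdot\,}$ for normal closure and $\Mod(\Sigma)$ for the mapping class
group.

\begin{pr}\label{fibration}
There is a Lefschetz fibration $A\to S^2$, with fiber $\Sigma$ of genus at least
$2$, nonseparating vanishing cycles and a section of odd self-intersection,
together with an epimorphism $\rho\colon\pi_1\Sigma\to G$ and a homomorphism
$P\colon F\to\Mod(\Sigma)$, such that the following holds.
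\begin{enumerate}
\item The vanishing cycles normally generate $\ker\rho$.
\item If $w\in F$ is trivial in $G$, then $P(w)$ lies in the monodromy group $H$
of $A$.
\item For every $w\in F$, the normal closure of $\rho(P(w)_*\ker\rho)$ in $G$ is
$\ncl w$.
\item There are disjoint simple closed curves $\gamma_1,\dots,\gamma_k$ in $\Sigma$
with $\rho(\gamma_i)$ conjugate to $g_i$, and simple closed curves
$\gamma_i^*\in\ker\rho$ such that $\gamma_i^*$ meets $\gamma_i$ transversely once
and misses the other $\gamma_j$.
\end{enumerate}
\end{pr}

\begin{proof}
\emph{The fiber.} Start with a surface of genus $k$ with one boundary component and
standard curves $a_i,b_i$. Map its fundamental group onto $G$ by $a_i\mapsto g_i$
and $b_i\mapsto1$. Draw the relators as generic immersed loops. Remove each
crossing by adding a small handle, and let each loop run once over one more small
handle, so that it becomes nonseparating. Send the two generators of every new
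handle to $1$. We obtain a surface $W$ and an epimorphism $\pi_1W\to G$ whose
kernel is normally generated by finitely many nonseparating simple closed curves
$c_j$. These are the $b_i$, the generators of the new handles, and the relator
loops. The epimorphism factors through the closed surface $S=W\cup D^2$.

Let $\Delta\subset W$ be a small disk away from the $a_i$ and $b_i$, and let $d$ be
large. Let $p\colon\Sigma\to S$ be the double cover that is trivial over
$W\setminus\Delta$, with two branch points in $\Delta$ and $2d-2$ in $S\setminus W$.
Thus $p^{-1}(W)$ consists of two copies $W_1,W_2$ of $W\setminus\Delta$, joined by
the tube $p^{-1}(\Delta)$. Define $\rho$ as the composite
$\pi_1\Sigma\to\pi_1S\to G$. The copies of $a_i$ and $b_i$ in $W_2$ satisfy (4).

By a \emph{lifted arc} we mean the preimage of an embedded arc in $S$ that joins
two branch points and avoids the others. It is a nonseparating simple closed curve
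in $\ker\rho$. Let $\Gamma\subset\Mod(\Sigma)$ be the group of mapping classes
that preserve $\rho$ up to conjugation. It contains the Dehn twist along every
curve in $\ker\rho$. It also contains every lift of a diffeomorphism of $S$ that is
isotopic to the identity when the branch points are forgotten.

Pushing a branch point around a loop changes a double cover by the mod $2$ class
dual to that loop. So any two double covers with $2d$ branch points are identified
by a diffeomorphism of $S$ isotopic to the identity. Likewise, any two lifted arcs
lie in the same $\Gamma$-orbit: carry one arc to the other by an isotopy of $S$ that
ends by preserving the branch set, and then restore the cover by pushing a third
branch point in the complement of the arc. We call the curves in this orbit
\emph{admissible}. Their Dehn twists generate a normal subgroup $\mathcal K$ of
$\Gamma$.

\smallskip
\emph{A basic fibration.} Give $S$ a complex structure and a line bundle
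$\mathcal L$ of degree $d$, and take a generic Lefschetz pencil in the very ample
system $|\mathcal L\boxtimes\mathcal O(2)|$ on $S\times\P^1$. The divisors that
contain some $\{\mathrm{pt}\}\times\P^1$ form a subset of codimension two, which the
pencil avoids. So every member is a double cover of $S$. A smooth member has $2d$
branch points, and we identify one of them with $p\colon\Sigma\to S$. A node arises
from the collision of two branch points, so every vanishing cycle is a lifted arc.

Blowing up the base points gives a Lefschetz fibration $A_0$ with a section of
square $-1$. As $\pi_1A_0=\pi_1S$, its vanishing cycles normally generate the kernel
of $\pi_1\Sigma\to\pi_1S$. By definition, every admissible curve is a vanishing
cycle of a conjugate of $A_0$ by an element of $\Gamma$, and all the vanishing
cycles of such a conjugate are admissible.

\smallskip
\emph{The homomorphism $P$.} Let $\Pi$ be the fundamental group of the unit tangent
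bundle of $W$; it maps onto $G$. Dragging $\Delta$ along framed loops defines a
homomorphism from $\Pi$ to the mapping class group of $W\setminus\Delta$; see
\cite[Section 4.2]{FM}. Applying it on $W_1$ and on $W_2$, we obtain homomorphisms
$P_1,P_2\colon\Pi\to\Mod(\Sigma)$ with commuting images. Each of them drags one foot
of the tube. The product $D(u)=P_1(u)P_2(u)$ is the lift of the map that drags
$\Delta$ in $S$, so it lies in $\Gamma$, and
\begin{equation}\label{conj}
D(u)P_1(v)D(u)^{-1}=P_1(uvu^{-1})\qquad\text{for }u,v\in\Pi.
\end{equation}
We claim that
\begin{equation}\label{inK}
D([\Pi,\Pi])\subset\mathcal K\qquad\text{and}\qquad
P_1(\ker(\Pi\to G))\subset\mathcal K.
\end{equation}

For the first inclusion, let $S^\circ$ be the complement in $S$ of a small disk
that misses $W$ and the branch points. Dragging $\Delta$ gives a homomorphism from
$\Pi$ to the braid group of $2d$ points in $S^\circ$. The quotient of that group by
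the half twists is $\pi_1(\mathrm{Sym}^{2d}S^\circ)=H_1(S^\circ)$, which is abelian.
So an element $u\in[\Pi,\Pi]$ gives a product of half twists and their inverses.
Take the lifts that are the identity over the removed disk. A half twist lifts to
the Dehn twist along a lifted arc, and therefore $D(u)\in\mathcal K$.

For the second inclusion, by (\ref{conj}) and the normality of $\mathcal K$, it
suffices to consider normal generators of $\ker(\Pi\to G)$. We take the circle
fiber and the curves $c_j$, isotoped to pass through $\Delta$. The circle fiber maps
to a twist along the core of the tube, which is a lifted arc. Up to such twists,
$P_1(c_j)$ is the product of opposite Dehn twists along two curves $c_j^\pm\subset
W_1$, parallel to $c_j$ on the two sides of $\Delta$. These curves lie in
$\ker\rho$. Since $p(c_j^\pm)$ does not separate $S$, some arc between two branch
points crosses it once, and the corresponding lifted arc meets $c_j^\pm$ once. Two
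curves that meet once are carried to each other by a product of the twists along
them, and here both twists lie in $\Gamma$. Hence $c_j^\pm$ is admissible, which
proves (\ref{inK}).

As $G$ is perfect, we can choose elements $x_i\in[\Pi,\Pi]$ that map to $g_i$. They
define a homomorphism $F\to\Pi$. We let $P$ be its composite with $P_1$, and we
regard $D$ as defined on $F$ in the same way.

\smallskip
\emph{The fibration $A$.} By (\ref{inK}), there is a finite set of admissible curves
whose twists generate a group containing all the $D(g_i)$ and all the $P(R_j)$.
Add the curves $c_j^+$ to this set. Let $A$ be the fiber sum of $A_0$ with finitely
many $\Gamma$-conjugates of $A_0$, chosen so that each curve of the set is a
vanishing cycle and the total number of summands is odd. The sections of square
$-1$ can be isotoped to match, and they give a section of odd square. All the
vanishing cycles lie in $\ker\rho$, and those of $A_0$ together with the $c_j^+$
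normally generate it. This proves (1). If $w$ is trivial in $G$, it is a product of
elements $uR_j^{\pm1}u^{-1}$ with $u\in F$. By (\ref{conj}), $P(w)$ is a product of
the $D(g_i)$, the $P(R_j)$ and their inverses, which proves (2).

For (3), undo the isotopy that defines $P(w)$ on $W_1$. This shows that
$p\circ P(w)$ is homotopic to a map that agrees with $p$ away from the tube and
sends the tube along the loop $w^{\pm1}$. So $\rho\circ P(w)_*$ and $\rho$ agree
modulo $\ncl w$, which gives one inclusion. For the other, take the lift of an arc
that starts at a branch point in $\Delta$, crosses $\partial\Delta$ once, and ends
outside $W$. It lies in $\ker\rho$ and runs once through the tube, so
$\rho\circ P(w)_*$ sends it to a conjugate of $w^{\pm1}$.
\end{proof}

To obtain symplectomorphisms, and not only deformation equivalences, we must
control the flux of the gluing maps. We do so with the balancing condition used by
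Seidel in \cite{Se2}.

\begin{lm}\label{extend}
There are a symplectic form on $A$ with symplectic fibers, a symplectic product
neighborhood $\Sigma\times D_\delta$ of a fiber, and a group $\mathcal B$ of area
preserving diffeomorphisms of $\Sigma$ that maps onto $\Mod(\Sigma)$, with the
following property. If the mapping class of $\psi\in\mathcal B$ lies in $H$, then
$\psi\times\id$ extends from $\Sigma\times D_\delta$ to a symplectomorphism of $A$.
\end{lm}

\begin{proof}
The fibers are irreducible, and the canonical class $K_A$ is positive on them. The
Thurston--Gompf construction \cite{G2} therefore gives a symplectic form $\omega$
with symplectic fibers, whose class is a positive combination of $K_A$ and a class
pulled back from $S^2$. Over the regular values, $[\omega]$ is then a multiple of the
Euler class of the vertical tangent bundle. So the pullback of $\omega$ to the
circle bundle of oriented vertical directions has a primitive $\theta$.

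Let $U\Sigma$ be the restriction of this circle bundle to a regular fiber $\Sigma$.
An area preserving map $\psi$ acts on $U\Sigma$ and determines a class
\[ [\psi^*\theta-\theta]\in H^1(U\Sigma,\R)=H^1(\Sigma,\R). \]
This is a crossed homomorphism, and we let $\mathcal B$ be its kernel. On the
identity component it is the flux, which is onto and has the Hamiltonian group as
its kernel. Hence $\mathcal B$ maps onto $\Mod(\Sigma)$, with the Hamiltonian group
as kernel. If $V$ is a horizontal vector field for the symplectic connection, then
$\iota_V\omega$ vanishes on the fibers. By Cartan's formula, the parallel transport
around any loop of regular values lies in $\mathcal B$. The preimage of $H$ in
$\mathcal B$ is thus generated by the Hamiltonian diffeomorphisms and the parallel
transports around finitely many loops, and it suffices to extend these.

Fix a product neighborhood of $\Sigma$ whose framing is the one given by the base.
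Parallel transport along one of the loops is an isotopy of symplectic embeddings of
$\Sigma$, from the inclusion to a map $\psi$, and it preserves this framing. By the
symplectic neighborhood theorem with parameters, for small $\delta$ it extends to
an isotopy of symplectic embeddings of $\Sigma\times D_{2\delta}$, from the
inclusion to $\psi\times\id$. The closed $1$-forms that generate this isotopy vanish
on the moving fiber, so they are exact. Cutting off their primitives gives a
Hamiltonian isotopy of $A$. One value of $\delta$ serves for all of the finitely
many loops. Finally, a Hamiltonian diffeomorphism of $\Sigma$ is extended by
multiplying its Hamiltonian by a radial function that equals $1$ on $D_\delta$ and
is supported in $D_{2\delta}$.
\end{proof}

\section{Twisted fiber sums and the recognition problem}\label{sums}

We begin by choosing the group. There is a finitely presented, torsion free group
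with unsolvable word problem, since the Novikov--Boone groups are built from free
groups by HNN extensions \cite[Chapter IV]{LS}. For each nontrivial generator of
such a group, amalgamate a copy of Higman's four-generator group \cite{Hi} along
the infinite cyclic subgroup that it generates. Higman's group is finitely
presented, perfect and torsion free. So the result is a finitely presented,
perfect, torsion free group $G_0$ with unsolvable word problem.

Let $u_2,u_3,\dots$ be a computable enumeration of the words in the generators of
$G_0$. The set $\mathcal S=\{n: u_n=1\text{ in }G_0\}$ is not recursive. Let $G_0'$
be a second copy of $G_0$, fix a nontrivial element $y\in G_0'$, and put
\[ G=G_0*G_0',\qquad w_n=[u_n,y]^n. \]

\begin{lm}\label{torsion}
If $n\in\mathcal S$, then $w_n=1$ in $G$. If $n\notin\mathcal S$, then the largest
order of a torsion element of $G/\ncl{w_n}$ is $n$.
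\end{lm}

\begin{proof}
The first claim is clear. Let $\Lambda_n=\langle u,y\mid[u,y]^n\rangle$ be the
orbifold fundamental group of a torus with one cone point of order $n$. In this
group $u$ and $y$ have infinite order, and the largest order of a torsion element
is $n$. If $n\notin\mathcal S$, then $u_n$ has infinite order in $G_0$, and
\[ G/\ncl{w_n}=G_0*_{u_n=u}\Lambda_n*_{\langle y\rangle}G_0'. \]
Every torsion element of an amalgamated product is conjugate into a factor.
\end{proof}

Apply Proposition \ref{fibration} and Lemma \ref{extend} to $G$, noting that
$k\geq2$. Let $B_0=A\#_{\id}A$. Its neck is the symplectic product of $\Sigma$ with
an annulus. Let $c$ be a core circle of the annulus, and put $L_i=\gamma_i\times c$.
These are disjoint Lagrangian tori, the rim tori of the sum. As the surface
$\Sigma\subset B_0$ we take the fiber over a point of the annulus that is not on
$c$. We give it a product neighborhood of radius less than $\delta$, disjoint from
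$L$, and we use that radius in all further sums.

Since $A$ has a section, $\pi_1(A\setminus\Sigma)=G$ by Proposition
\ref{fibration}(1), and hence $\pi_1B_0=G$. The meridians of $\Sigma$ and of the
$L_i$ are trivial in $\pi_1(B_0\setminus(L\cup\Sigma))$. For $\Sigma$, this is because
the sections glue to a sphere that meets $\Sigma$ once and can be taken disjoint
from $L$. For $L_i$, consider the product of $\gamma_i^*$ with an arc across the
annulus. It can be chosen to meet $L\cup\Sigma$ in a single transverse point, lying
on $L_i$. Its two boundary circles are nullhomotopic in the two copies of $A$, away
from the neck, because $\gamma_i^*\in\ker\rho$. Therefore
$\pi_1(B_0\setminus(L\cup\Sigma))=G$, which is perfect. Let $B\supset T$ be the
symplectic manifold given by Proposition \ref{rigid}, using the curves
$\gamma_i\subset L_i$.

Fix representatives in $\mathcal B$ of the mapping classes $P(g_i)$. For a word
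$w\in F$, let $\psi(w)\in\mathcal B$ be the same word in these representatives, and
put
\[ Y(w)=A\#_{\psi(w)}B_0,\qquad X(w)=A\#_{\psi(w)}B. \]

\begin{lm}\label{sum}
The manifolds $X(w)$ have the following properties.
\begin{enumerate}
\item $b_+(X(w))>1$, the link $T$ is rigid in $X(w)$, and
$\pi_1(X(w)\setminus T)\cong G/\ncl w$.
\item They are simply connected, minimal, and all homeomorphic.
\item If $w=1$ in $G$, then $X(w)$ is symplectomorphic to $A\#_{\id}B$.
\end{enumerate}
\end{lm}

\begin{proof}
By van Kampen's theorem, $\pi_1Y(w)$ is the quotient of $\pi_1\Sigma$ by $\ker\rho$
and $P(w)_*\ker\rho$. This is $G/\ncl w$ by Proposition \ref{fibration}(3). The
meridians of $L$ are trivial in its complement, so
\[ \pi_1(X(w)\setminus T)=\pi_1(Y(w)\setminus L)=G/\ncl w. \]
This group is perfect, and Proposition \ref{rigid} shows that $T$ is rigid. The
classes $[T_i]$ span an isotropic subspace of dimension $k\geq2$, so
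$b_+(X(w))>1$. In the same way, the classes $[L_i]$ show that $b_+(Y(w))>1$. This
proves (1).

Filling in $T$ imposes the relations $m_i^2\gamma_i=1$. As the $m_i$ are trivial,
these relations kill the generators $g_i$, and $X(w)$ is simply connected. Its Euler
characteristic and signature do not depend on $w$, by additivity. The sections of
the three copies of $A$ can be isotoped to match and to avoid $L$, and they give a
sphere of odd square in $X(w)$. The intersection forms are therefore odd and
indefinite, with the same rank and signature. By Freedman's theorem \cite{Fr}, the
$X(w)$ are homeomorphic.

Suppose that $E$ is the class of a symplectic $(-1)$-sphere in $X(w)$. For generic
$J$ it has an embedded $J$-holomorphic representative, and by Proposition
\ref{persist} the link $T$ is isotopic to a $J$-holomorphic link. Thus
$E\cdot[T_i]\geq0$. On the other hand, $2[T_i]-K$ is a basic class, so the blowup
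formula gives $(2[T_i]-K)\cdot E=\pm1$. As $K\cdot E=-1$, we conclude that
$E\cdot[T_i]=0$, and the sphere is disjoint from the link. Hence $Y(w)\setminus L$
contains a smoothly embedded $(-1)$-sphere. But $Y(w)$ is a fiber sum of
nontrivial, relatively minimal Lefschetz fibrations, so it is minimal by Usher's
theorem \cite{U}. A minimal symplectic $4$-manifold with $b_+>1$ contains no smooth
$(-1)$-sphere \cite{T}, \cite{Li}. This contradiction completes the proof of (2).

If $w=1$ in $G$, then the mapping class of $\psi(w)$ lies in $H$, by Proposition
\ref{fibration}(2). By Lemma \ref{extend}, $\psi(w)\times\id$ extends to a
symplectomorphism of $A$. Together with the identity of $B$, this map gives the
symplectomorphism required in (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\psi_n=\psi(w_n)$, so that $X_n=X(w_n)$. Parts (1) and (2) follow from Lemmas
\ref{torsion} and \ref{sum}. By the same lemmas, as $n$ ranges over the complement of
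$\mathcal S$, the rigid links $T\subset X_n$ have complements with pairwise
nonisomorphic fundamental groups. Corollary \ref{finite} then gives (3). For either
equivalence relation, the set of $n$ such that $X_n$ is equivalent to $X$ differs
from $\mathcal S$ by a finite set. So it is not recursive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A recursive set that contains $\mathcal S$ must contain infinitely many
$n\notin\mathcal S$. By Theorem \ref{main}(3), the corresponding manifolds $X_n$ lie
in infinitely many deformation equivalence classes. For (1), apply this remark to
the set $\{n:I(X_n)=I(X)\}$. For (2), note that a triangulation of $X_n$ can be
computed from the word $\psi_n$. If the diffeomorphism problem is decidable, the
remark therefore applies to the set of $n$ for which $X_n$ is diffeomorphic to $X$.
\end{proof}

\end{document}
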